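\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\EE{\mathbb E}
\def\D{\mathcal D}
\def\A{\mathcal A}
\def\U{\mathcal U}
\def\W{\mathcal W}
\def\vs{\varsigma}
\def\ve{\varepsilon}
\def\tO{\widetilde O}
\def\les{\lessapprox}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\begin{document}

\title[Bound states for periodic Maxwell operators]{Bound states for the Maxwell operator with smooth periodic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Maxwell operator of a lossless medium filling $\R^3$, with smooth, periodic, positive definite permittivity and permeability, can have a non-zero eigenvalue. The eigenfunction decays doubly exponentially. The anisotropy of the medium can be arbitrarily weak, whereas smooth isotropic media are known to have absolutely continuous spectrum. Outside a ball the field is built from random Gaussian beams, whose errors in all the periodicity cells are cancelled by a single periodic scalar function. Inside the ball it is obtained by extending a contact form and by homogenization. As a consequence, the curl operator of a smooth periodic Riemannian metric on $\R^3$ can have a square integrable eigenfield with non-zero eigenvalue.
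\end{abstract}

\maketitle

\section{Introduction}

In this paper we ask whether a photonic crystal without defects can trap light. Let the permittivity $\ve$ and the permeability $\mu$ be periodic functions on $\R^3$ with values in the real, symmetric, positive definite matrices. The electromagnetic field evolves according to the Maxwell operator
$$
\mathcal M(E,H):=(i\ve^{-1}\curl H,\,-i\mu^{-1}\curl E)\,.
$$
It is self-adjoint, for the energy scalar product, in the space of square integrable fields with $\dv\ve E=\dv\mu H=0$. By Floquet theory its spectrum is absolutely continuous unless some band function is constant, that is, unless $\mathcal M$ has an eigenvalue.

It has long been expected that the periodic operators of mathematical physics have no eigenvalues when their coefficients are regular (see \cite{K1} for photonic crystals, and \cite{K2}, Conjecture 6.13, for second order elliptic operators). This was proved by Thomas \cite{Th} for Schr\"odinger operators, and by Morame \cite{Mo} for $\mathcal M$ when $\ve$ and $\mu$ are smooth \emph{scalar} functions (see also \cite{Su}). The method does not reach anisotropic media. Even for scalar operators, the results on variable metrics in dimension three need a reflection symmetry \cite{Fr}, a product structure \cite{KU}, or a generic metric \cite{Ge}. In the opposite direction, Filonov \cite{Fi} for a scalar equation and Demchenko \cite{De} for the Maxwell system found compactly supported solutions, which give eigenvalues after periodization. Their coefficients are only H\"older continuous, and unique continuation rules out such examples in a smooth medium. Krymskii, Logunov and Pagano \cite{KLP} obtained doubly exponential decay on a cylinder with $C^1$ coefficients, but these are not periodic along the cylinder. To our knowledge the question for smooth anisotropic crystals has remained open.

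We prove that eigenvalues do occur (see Theorem \ref{main}). The medium is
$$
\ve=\mu=\sigma^2A\,,
$$
where $A$ is a diagonal matrix of trigonometric polynomials, uniformly as close to the identity as we wish, and $\sigma$ is a positive periodic $C^\infty$ function. Since $\ve=\mu$, it is enough to find a real, square integrable solution of
\begin{equation}\label{bel}
\curl E=\sigma^2AE\,,
\end{equation}
because then $\mathcal M(E,-iE)=(E,-iE)$.

Let us describe the idea. A field which decays very fast varies on a scale much shorter than the wavelength, so it is almost a gradient, $E\approx\nabla(u/\sigma)$. The divergence of (\ref{bel}) then reads
$$
-\dv A\nabla u+Vu\approx0\,,\qquad V=\sigma^{-1}\dv A\nabla\sigma\,.
$$
In the examples of non-uniqueness and of fast decay in \cite{AB}, \cite{Me} one glues local solutions and lets a potential absorb the error. Here the potential is periodic, so one function must absorb the errors of infinitely many cells. We take for $u$ a sum of Gaussian beams with independent random phases. The correction of $V$ made for one cell is then almost invisible to the others.

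In Section 2 we choose $A$ and the profile of decay, in such a way that beams exist at every point outside a ball. Section 3 contains the probabilistic estimate. It has one exception, caused by the symmetry of the operator: two cells interact where their rates of decay are opposite. For this reason the linearized problem is solved in Section 4 only up to one real number for each pair of opposite lattice vectors (see Theorem \ref{linear}). In Section 5 we solve (\ref{bel}) outside a ball, up to the same numbers. In Section 6 we continue the field into the ball, keeping the medium positive. There we use the correspondence between solutions of (\ref{bel}) and contact forms (see \cite{EG}), and we replace an anisotropic medium by a scalar composite, as is done for cloaking in \cite{GKLU}. In Section 7 the symmetry of the operator forces the remaining numbers to vanish.

\section{The profile of decay}

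We first fix some notation. The dot is the bilinear product on $\mathbb C^3$, and $B_r:=\{|x|<r\}$. The function $\chi:\R\to[0,1]$ is smooth and non-increasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. There are two large parameters, a frequency $k_0$ and an integer period $N$, which are chosen in this order. Constants $c,C>0$ do not depend on them, unless we say so. We put $\T:=\R^3/N\Z^3$.

Given a real function $\varphi$ with $\nabla\varphi\ne0$, the operator $-e^{-\varphi}\dv A\nabla e^{\varphi}$ has the symbol
$$
p(x,\xi):=-A\zeta\cdot\zeta\,,\qquad\zeta:=\nabla\varphi+i\xi\,.
$$
For fixed $x$ the zeros of $p$ form an ellipse $\Sigma(x)$. We shall need the normalized Poisson bracket
\begin{equation}\label{Q}
Q:=-\frac{\{\re p,\im p\}}{4|\nabla\varphi|^3}
=\frac{\varphi''A\zeta\cdot A\bar\zeta+\frac12\re\big(((A\bar\zeta\cdot\nabla)A)\,\zeta\cdot\zeta\big)}{|\nabla\varphi|^3}\,,
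\end{equation}
which is even in $\xi$.

Let $\ell_1,\dots,\ell_4$ be the vectors $(\pm1,\pm1,\pm1)$ with an even number of minus signs, and put
$$
\phi_0(x):=-\sum_i2^{\ell_i\cdot x}\,,\qquad k(x):=k_0\max_i2^{\ell_i\cdot x}\,.
$$
The function $\phi_0$ is strictly concave, with its maximum at $0$, and $k_0|\nabla\phi_0|\asymp k$ for $|x|\ge1$. For $n\in N\Z^3\setminus\{0\}$ let $\lambda_i$ be equal to $\ell_i\cdot n$, $1$ or $0$ according as $\ell_i\cdot n$ is positive, zero or negative. Put $\lambda:=\frac14\sum\lambda_i$ and $x_n:=-\frac14\sum\lambda_i\ell_i\in\frac14\Z^3$. Then
\begin{equation}\label{sum}
\phi_0(x)+\phi_0(x+n)=-2^{\lambda}\sum_i\big(1+O(2^{-N})\big)\,2^{\ell_i\cdot(x-x_n)}\,,
\end{equation}
with remainders independent of $x$. Moreover
$$
x_{-n}=x_n+n\,,\qquad k(x_n)=k(x_{-n})=k_02^\lambda\ge k_02^{N/4}\,.
$$

Given $\delta$ with $1/(4\delta)\in\mathbb N$, let $I_j$ be the cubes of side $\delta$ centred at the points $o_j\in\delta\Z^3$ with $|o_j|\ge2$. We write $tI_j$ for the concentric dilate, and $I_j^*:=1.6\,I_j$, $k_j:=k(o_j)$. Functions on $I_j^*$ are also regarded as functions on its image in $\T$. Two cubes are \emph{partners}, written $j\sim j'$, if $o_j=x_n$ and $o_{j'}=x_{-n}$ for some $n$. Partners have the same image in $\T$, and $k_j=k_{j'}$. A cube may have several partners.

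\begin{lemma}\label{weight}
Let $\tau>0$. There are a diagonal matrix $A$ of $\Z^3$-periodic trigonometric polynomials with $|A-1|\le\tau$, a function $\phi\asymp-k$, and constants $C_0,c_0,\rho,\delta>0$ with the following properties for large $N$. Put
$$
\phi_j:=\phi-c_0k_j|x-o_j|^2\quad\text{on }I_j^*\,,
$$
and let $p_j,\Sigma_j,Q_j$ correspond to $\phi_j$.

\noindent 1. One has $|\nabla\phi_j|\asymp k_j$ and $|\partial^\beta\phi_j|\le C_\beta k_j$. There is $\xi_j^*$ such that, for all $x\in I_j^*$, the ellipse $\Sigma_j(x)$ passes within $\rho k_j/4$ of $\xi^*_j$, and $Q_j(x,\xi)\ge7C_0$ for $|\xi\pm\xi_j^*|\le3\rho k_j$.

\noindent 2. Let $x\in I_j^*\cap I_{j'}^*$ in $\T$, $|\xi|\le2|\nabla\phi_j|$ and $|\xi'|\le2|\nabla\phi_{j'}|$. If $Q_j(x,\xi)\ge7C_0$ and $Q_{j'}(x,\xi')\le2C_0$, then $|\nabla\phi_j-\nabla\phi_{j'}|+|\xi\pm\xi'|\ge ck_j$.

\noindent 3. Put $\psi:=\phi_j+\phi_{j'}$ on $I_j^*\cap I^*_{j'}\subset\T$. If $j\not\sim j'$, then $|\nabla\psi|\ge c(k_j+k_{j'})$. If $j\sim j'$, then $\psi''\le-ck_j$, and $\psi$ has its maximum within $O(2^{-N})$ of the centre.

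\noindent 4. On $\R^3\setminus B_{5/2}$ put $\Phi(x):=\max\{\phi_j(x):x\in I_j^*\}$, and let $c_1:=c_0\delta^2/40$. Then $\phi_j\le\Phi-2c_1k$ on $I_j^*\setminus1.1I_j$, and $\phi_j\ge\Phi-c_1k$ on $(1+\delta)I_j$.

\noindent 5. Put $\psi_n:=\phi+\phi(\cdot+n)$. For $|x-x_n|\ge\delta/5$,
$$
\psi_n(x)\le\psi_n(x_n)-c\big(k(x)+k(x+n)+k(x_n)\big)\,.
$$
\end{lemma}

\begin{proof}
Let $\eta$ be small, with $1/(8\pi\eta)\in\mathbb N$. Write $y=x/\eta$ and $\omega=\nabla\phi_0/|\nabla\phi_0|$. With indices modulo $3$, we take
$$
A_{i+1,i+1}:=1+\eta Kt_i\sin y_i\,,\qquad
\phi:=k_0\big(\phi_0+\eta^2|\nabla\phi_0|\,F(y,\omega)\big)\,,
$$
where $F$ is smooth and $2\pi$-periodic in $y$. In $B_1$ we put $\phi:=k_0\phi_0$. Let $C_0\ge1$ bound $9|\phi_0''|/|\nabla\phi_0|$ outside $B_1$. Once $t_i$, $K$, $F$ are fixed, (\ref{Q}) gives, for small $\eta$, $c_0$, $\delta$ and for $|\xi|\le2|\nabla\phi_j|$,
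\begin{equation}\label{QQ}
|Q_j(x,\xi)-\mathcal Q(y,z)|\le2C_0\,,\qquad z:=(\nabla\phi_j+i\xi)/|\nabla\phi_j|\,,
\end{equation}
where
$$
\mathcal Q(y,z):=F''_{yy}(y,\re z)\,z\cdot\bar z+\frac K2\sum_it_i\cos y_i\,\re(\bar z_iz_{i+1}^2)\,.
$$
Since $\mathcal Q$ is uniformly continuous and even in $\im z$, this implies 2.

We now choose $F=KF_1+F_2$. Let $z=\omega+i\beta$, with $\beta$ on the unit circle orthogonal to $\omega$. The means over $\beta$ of $|z_i|^2$ and of $\re(\bar z_iz_{i+1}^2)$ are $(1+\omega_i^2)/2$ and $-\omega_i(1-\omega_{i+1}^2)/2$. Put
$$
F_1:=\sum_it_ia_i(\omega)(1-\cos y_i)\,,\qquad a_i:=\frac{\omega_i(1-\omega_{i+1}^2)}{2(1+\omega_i^2)}\,.
$$
Then $\mathcal Q=Kq+F_2''z\cdot\bar z$, where
$$
q:=\sum_it_iq_i\cos y_i\,,\qquad q_i:=\tfrac12\re(\bar z_iz_{i+1}^2)+a_i|z_i|^2\,.
$$
On the circle each $q_i$ is a quadratic form in $\beta$ with mean zero. If $\omega_i\ne0$ it is not zero, because it equals $-\omega_i/(2+2\omega_i^2)$ when $\beta$ lies in the plane of $\omega$ and $e_{i+1}$. Let $q^*(y,\omega)$ be the mean of $q^2$. Then $\max_\beta q\ge\sqrt{q^*}$. If all $t_i\ne0$, then for each $\omega$ the function $q^*$ is a non-zero trigonometric polynomial in $y$.

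The directions $\omega(x_n)$ lie within $O(2^{-N})$ of a finite set $\mathcal O$, namely that of the directions of the non-zero sums $-\sum\theta_i\ell_i$ with $\theta_i\in\{0,\frac12,1\}$. We fix generic $t_i\neq0$, so that $q^*(0,\omega)>0$ on $\mathcal O$. Let $h:=\chi(q^*/\kappa)$, let $\langle h\rangle$ be its mean in $y$, and define $F_2$ by
$$
\tfrac12\big(\Delta_y+(\omega\cdot\nabla_y)^2\big)F_2=20C_0\,(h-\langle h\rangle)\,,\qquad F_2(0,\omega)=0\,.
$$
The left side is the mean of $F_2''z\cdot\bar z$ over $\beta$. The function $F_2$ is even in $y$ and in $\omega$.

As $\kappa\to0$ we have $h\to0$ in $L^4$, uniformly in $\omega$ by Dini's theorem. Hence $F_2\to0$ in $C^1_y$. For $\omega\in\mathcal O$ the function $h$ vanishes near $y=0$, so there the convergence holds in $C^2_y$. We can thus fix $\kappa$ so that $\langle h\rangle\le1/2$ and
\begin{equation}\label{F2}
|\nabla_yF_2(y,\omega)|\le c_2|y|\,,\qquad y\in\R^3\,,\ \omega\in\mathcal O\,,
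\end{equation}
where $c_2$ is a small constant depending only on $\phi_0$.

Where $q^*\le\kappa$, the mean of $\mathcal Q$ is at least $10C_0$. We fix $K$ so large that $\max_\beta\mathcal Q\ge10C_0$ also where $q^*\ge\kappa$. Then 1 follows from (\ref{QQ}) and continuity, on choosing $\eta$, $c_0$, $\rho$, $\delta$ small in this order.

Next we claim that, for $|x-x_n|\le1$,
\begin{equation}\label{conc}
\nabla\psi_n(x)\cdot(x-x_n)\le\big(-c|x-x_n|^2+C2^{-N}\big)k(x_n)\,,\qquad\psi_n''(x_n)\le-ck(x_n)\,.
\end{equation}
By (\ref{sum}) this is true without the terms containing $F$. Their gradient is $O(\eta k)$, which is harmless for $|x-x_n|\ge C'\eta$, with $C'$ independent of $\eta$. Let $|x-x_n|\le C'\eta$. The points $x_{\pm n}/\eta$ belong to $2\pi\Z^3$, where $F$ vanishes to second order. The vectors $\nabla\phi_0(x)$ and $\nabla\phi_0(x+n)$ are opposite, up to a relative error $O(\eta+2^{-N})$. Since $F_1$ is odd in $\omega$, its two contributions cancel up to that error. By (\ref{F2}) the gradient of the terms containing $F$ is therefore at most $(Cc_2+O(\eta+2^{-N}))\,k\,|x-x_n|$, with $C$ depending only on $\phi_0$. This proves (\ref{conc}).

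For $|x-x_n|\ge1$ the terms containing $F$ are negligible with respect to (\ref{sum}) and to its gradient. Together with (\ref{conc}) this gives 5. It also gives 3, if $c_0$ is small: the quadratic terms change the gradient by $O(c_0\delta(k_j+k_{j'}))$, and a point at distance less than $\delta/5$ from $x_n$ belongs only to the cube $I^*_j$ centred at $x_n$. Finally, if $x\in I_{j'}\setminus1.1I_j$, then $|x-o_j|^2-|x-o_{j'}|^2\ge\delta^2/10$. Since $k_j=(1+O(\delta))k(x)$ on $I_j^*$, we obtain 4.
\end{proof}

\section{Random Gaussian beams}

When a cube is fixed we write
$$
k:=k_j\,,\qquad J:=\lceil k^{1/100}\rceil\,.
$$
The notation $X\les Y$, or $X=\tO(Y)$, means that $|X|\le C_sk^sY$ for every $s>0$, uniformly in $j$, $k_0$, $N$. Only $O(\log^3k)$ cubes have $k_j\le k$. Thus this notation absorbs sums over cubes of comparable frequency. Norms without a subscript are those of $L^2(\T)$.

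Cutting off the non-affine part of $\phi_j$, we extend $\nabla\phi_j$ to a curl-free field $\alpha_j$ on $\T$, constant outside $2I_j$, with $|\alpha_j|\asymp k$. We put
$$
\D_j:=\nabla+\alpha_j\,,\qquad P_j:=-\D_j\cdot A\D_j\,.
$$
Let $\chi_j$ be equal to $1$ on $1.2I_j$ and supported in $1.3I_j$. Let $\tilde\chi_j$ be equal to $1$ on $1.3I_j$ and supported in $1.4I_j$. Both are translates of fixed smooth functions.

A \emph{cutoff} is the left quantization $\Op(\pi)$ on $\T$ of a real symbol, even in $\xi$, supported in $I_j^*\times\{|\xi|\le Ck\}$, which loses at most a factor $CJ^{10}$ for each derivative in $(x,\xi/k)$. The semiclassical calculus with parameter $1/k$ (see \cite{Z}, chapter 4) applies to cutoffs, uniformly in $N$. We shall use
\begin{align*}
\Pi^0_j&:=\Op\big(\chi_j\,\chi(J^{10}|p_j|/k^2)\,\chi(2Q_j/C_0)\big)\,,\\
\Pi_j&:=\Op\big(\tilde\chi_j\,\chi(J^{10}|p_j|/2k^2)\,\chi(Q_j/C_0)\big)\,,\\
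\Xi^s_{jj'}&:=\Op\big(\chi_j\,\chi(J^s|\alpha_j+\alpha_{j'}+i\xi|/k)\big)\,,\qquad j\sim j'\,.
\end{align*}
Note that $\Pi_j^0\Pi_j=\Pi_j^0+O(k^{-\infty})$. These two cutoffs select the region in which we cannot invert $P_j$.

By Lemma \ref{weight} we can choose points $\xi_b(x)\in\Sigma_j(x)$, $1\le b\le J$, smooth in $x$ and equally spaced on an arc of length $\asymp k$ within $\rho k/2$ of $\xi_j^*$. A \emph{random wave of order $s$} of the cube $I_j$ is a function $\U=\sum_b\U_b$, supported in $I_j^*$, with
$$
\U_b(x)=J^{-1/2}\sum_y\re\Big(\epsilon_{jby}\,e^{i\xi_b(y)\cdot x}\,a_{by}\big(k^{1/2}(x-y)\big)\Big)\,.
$$
Here $y$ runs over $k^{-1/2}\Z^3\cap1.5I_j$. The functions $k^{-s}a_{by}$ are deterministic and bounded in the Schwartz space. The phases $\epsilon_{jby}$ are independent and uniform on the unit circle, and they are the same for all waves of one cube. Clearly $|\U_b|\le CJ^{-1/2}k^s$. Between cutoffs, multiplication by $\U_b$ moves $(x,\xi)$ to $(x,\xi\pm\xi_b(x))$, up to $O(k^{-\infty})$.

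We recall H\"ormander's construction (\cite{H}, chapter VI; see \cite{DSZ} for the semiclassical form). At a zero $(y,\xi)$ of $p_j$ where $\{\re p_j,\im p_j\}\le-ck^3$, there is a function $e^{ik\vartheta}a$, supported near $y$, with
$$
\vartheta(y)=0\,,\quad k\nabla\vartheta(y)=\xi\,,\quad\im\vartheta\ge c|x-y|^2\,,\quad a(y)=1\,,
$$
and $P_j(e^{ik\vartheta}a)=O(k^{-\infty})$. The derivatives of $\vartheta$ and $a$ are uniformly bounded. Using these beams at the points $(y,\xi_b(y))$ we obtain a random wave $U_j$ of order $0$ such that
$$
P_jU_j=O(k^{-\infty})\,,\qquad\EE\,U_j^2\asymp1\quad\text{on }1.5I_j\,.
$$
Let $U_j^\flat$ be the random wave of order $0$ which equals $U_j/\EE U_j^2$ near $1.4I_j$ and is cut off inside $1.5I_j$.

In the next lemma the waves and the cutoffs are given in advance, in bounded number for each choice of the cubes.

\begin{lemma}\label{random}
For large $k_0$ and $N$ the phases can be fixed so that the following hold.

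\noindent 1. A wave of order $s$ satisfies $\|\U\|_\infty\les k^s$.

\noindent 2. Let $k_j\asymp k_{j'}$ and $s\in\{7,10\}$. Let $\Pi$ be a cutoff over $1.4I_j$, supported where $|p_j|\le CJ^{-s}k^2$ and $Q_j\le2C_0$. Then, up to $\tO(J^{-1/2})$ in operator norm,
$$
\Pi^0_{j'}U_{j'}U_j^\flat\,\Pi=
\begin{cases}
\Pi_j^0\,\Pi&\text{if }j'=j\,,\\
\Pi^0_{j'}U_j^\flat\,\Xi^{s-3}_{jj'}U_{j'}\Pi&\text{if }j'\sim j\,,\\
0&\text{otherwise.}
\end{cases}
$$

\noindent 3. If $j',j''\sim j$ and $\U$ is a wave of order $0$ of $I_{j'}$, then
$$
\Xi^4_{jj''}\big(U_{j''}\U-\EE(U_{j''}\U)\big)\Xi^6_{jj'}=\tO(J^{-1/2})\,.
$$
\end{lemma}

\begin{proof}
It is enough to bound the expectations, up to powers of $\log k$. Indeed Markov's inequality then bounds each probability of failure by $(\log k)^{-20}$, and the sum of these over all triples of cubes of comparable frequency is less than $1$ for large $k_0$. Statement 1 follows from Hoeffding's inequality on a grid of mesh $k^{-2}$.

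For 2 we must compare $S:=\Pi^0_{j'}U_j^\flat\,\Theta\,U_{j'}\Pi$ with its expectation, where $\Theta=1-\Xi^{s-3}_{jj'}$ for partners and $\Theta=1$ otherwise. Expanding the two waves we get $S=\sum S_{bb'}$, with $\|S_{bb'}\|\le C/J$. The term $S_{bb'}$ connects an input $(x,\xi)$ to the outputs $(x,\xi')$ with
$$
\xi'=\xi+\beta+\beta'\,,\qquad\beta=\pm\xi_b(x)\in\Sigma_j(x)\,,\quad\beta'=\pm\xi_{b'}(x)\in\Sigma_{j'}(x)\,.
$$
We claim that, for fixed $b$, each input and each output is involved for a bounded number of $b'$ only.

To see this, scale $k$ to $1$ and normalize $A(x)$ to the identity. For bounded $z\in\mathbb C^3$ consider, on the circle $\beta'\in\Sigma_{j'}(x)$, the trigonometric polynomial of degree one
$$
h_z(\beta'):=(z+\alpha_{j'}+i\beta')^2=z\cdot z+2z\cdot\alpha_{j'}+2iz\cdot\beta'\,.
$$
Its non-constant part controls the component of $z$ orthogonal to $\alpha_{j'}$. For $z=t\alpha_{j'}$ it equals $t(t+2)|\alpha_{j'}|^2$. Hence $\sup|h_z|\ge c\,d(z)$, where $d(z):=\min(|z|,|z+2\alpha_{j'}|)$. It follows that $\{|h_z|\le CJ^{-s}\}$ is covered by two arcs of length $C(J^{-s}/d(z))^{1/2}$. If $d(z)\ge cJ^{3-s}$, these arcs contain a bounded number of the points $\pm\xi_{b'}$.

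For a fixed input take $z=i(\xi+\beta)$. Then $h_z=-p_{j'}(x,\xi')$, which must be $O(J^{-10})$, and $d(z)\ge c$ by part 1 of Lemma \ref{weight}. For a fixed output take $z=-(\alpha_j+\alpha_{j'})-i(\xi'-\beta)$. Then $h_z=-p_j(x,\xi)$, which must be $O(J^{-s})$. We have $|z+2\alpha_{j'}|\ge c$ by part 2 of that lemma. We have $|z|\ge c$ by part 3 if $j\not\sim j'$, and $|z|\ge cJ^{3-s}$ because of $\Theta$ if $j\sim j'$. The claim is proved, and the proof is unaffected if the supports are enlarged by $O(J^{-10})$.

For fixed $b$ we can therefore insert on both sides of $S_{bb'}$, up to $O(k^{-\infty})$, cutoffs whose supports have bounded overlap in $b'$. By the Cauchy--Schwarz inequality
\begin{equation}\label{schur}
\Big\|\sum_{b'\in\mathcal B}S_{bb'}\Big\|\le C/J
\end{equation}
for every set $\mathcal B$ of indices and all values of the phases.

The Schatten class of exponent $r\ge2$ has type $2$ with constant $C\sqrt r$ (see \cite{TJ}). Our operators have Hilbert--Schmidt norm at most $k^C$. Taking $r=\log k$, we see that a sum of $O(J)$ independent centred operators of this kind, each of norm $O(1/J)$, has expected norm at most $C(\log k/J)^{1/2}$. If $j\ne j'$ we apply this to the sums (\ref{schur}), conditionally on $U_{j'}$. If $j=j'$ we apply it first to the terms $S_{bb}-\EE S_{bb}$. The rest of $S$ is four times the average, over all subsets $\mathcal B$, of $\sum_{b\notin\mathcal B}\sum_{b'\in\mathcal B}S_{bb'}$, and we condition on the phases with index in $\mathcal B$. This proves 2.

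The proof of 3 is the same. There the counting is immediate, since the two cutoffs have radius $O(J^{-4}k)$ in $\xi$, while the points $\xi_b$ are $ck/J$ apart.
\end{proof}

From now on the phases are fixed in this way.

\section{The linearized problem}

To obtain a $C^\infty$ medium we use the weight
$$
\Omega(t):=(1+t)^4\prod_{i\ge1}(1+t/r_i)\,,\qquad t\ge0\,,
$$
which grows faster than any power. The remainders $O(k^{-\infty})$ in this paper come from finitely many estimates, which do not depend on $\Omega$, $k_0$, $N$ or the phases. We let $r_i\to\infty$ so fast that they remain $O(k^{-\infty})$ after multiplication by $\Omega(k)$, and that $t\Omega'(t)/\Omega(t)\le C+\log\log(t+3)$. In particular $\Omega(Ck)\les\Omega(k/\log k)$.

Let $D:=-i\nabla$, and let $\A$ be the space of functions on $\T$ with norm $\|q\|_\A:=\|\Omega(|D|)q\|$. Since $(1+t)^{-4}\Omega(t)$ is submultiplicative, $\A$ is an algebra. It embeds in every $C^s$. The constants are uniform in $N$.

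For each cube choose an even smooth function $0\le\theta_j\le1$, with uniformly bounded derivatives. We require $\theta_j(\xi/k)=0$ within $\rho k$ of $\pm\xi_j^*$, and $\theta_j(\xi/k)=1$ at distance at least $2\rho k$ from both points. Put
$$
m_j(\xi):=\Omega(k)^{\theta_j(\xi/k)}\,,\qquad\|v\|_j:=\|m_j(D)v\|\,,
$$
$$
[v]_s:=\|\langle D/k\rangle^sv\|_j+\|v^{\rm lo}\|_\infty\,,\qquad v^{\rm lo}:=\chi(|D|/C_1k)v\,.
$$
Here $C_1$ is so large that $m_j=\Omega(k)$ for $|\xi|\ge C_1k$. We also have $m_j=\Omega(k)$ on the support of the symbol of $\Pi_j$, whereas $[U_j]_2\les1$.

\begin{lemma}\label{prod}
One has
$$
[qv]_0\les\|q\|_\A\,[v]_0\,,\qquad\|qv\|_j\les J\,\|\langle D\rangle^{-1/100}q\|_\A\,[v]_0\,.
$$
Let $S$ be a semiclassical operator of order $s$ whose symbol does not depend on $x$ outside $2I_j$, or a product of such operators and entries of $A$. Then $[Sv]_{r}\les[v]_{r+s}$ for $r,r+s\ge0$, and
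\begin{equation}\label{conj}
\|(m_jSm_j^{-1}-S)v\|\les k^{-1}\|\langle D/k\rangle^sv\|\,.
\end{equation}
\end{lemma}

\begin{proof}
For $|\nu|\le k/\log k$ we have
$$
m_j(\xi+\nu)/m_j(\xi)\le\exp\big(C|\nu|k^{-1}\log\Omega(k)\big)\le1+|\nu|\,.
$$
The last inequality holds at both ends of the interval, hence on all of it by convexity. Let $q_>$ be the part of $q=\sum\hat q(\nu)e^{i\nu\cdot x}$ with $|\nu|>k/\log k$. Since $m_j\le\Omega(k)$ and $\|v-v^{\rm lo}\|\le\Omega(k)^{-1}\|v\|_j$,
$$
\|qv\|_j\le C\sum_\nu(1+|\nu|)|\hat q(\nu)|\,\|v\|_j+\Omega(k)\,\|q_>\|\,\|v^{\rm lo}\|_\infty\,.
$$
By Bernstein's inequality and $\Omega(k)\ge k^4$ we also have $\|(qv)^{\rm lo}\|_\infty\le C\|q\|_\infty[v]_0$. These bounds give the first two statements.

For $S$ we expand the symbol in a Fourier series in $x$. The modes $|\nu|>k/\log k$ contribute $O(k^{-\infty})$. For the other modes $m_j(\xi+\nu)/m_j(\xi)-1=\tO(k^{-1}\langle\nu\rangle^2)$, which gives (\ref{conj}). The supremum norm is treated as before, because $S$ is bounded on $L^\infty$ at frequencies $O(k)$.
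\end{proof}

For partners $j\sim j'$ we put $\psi:=\phi_j+\phi_{j'}$ and
$$
\gamma_{jj'}:=\chi_j^2e^\psi/\|\chi_j^2e^\psi\|=\gamma_{j'j}\,,\qquad\Gamma_{jj'}:=U_{j'}^\flat\gamma_{jj'}\,.
$$
By part 3 of Lemma \ref{random}, for $j''\sim j$,
\begin{equation}\label{Gam}
\Xi^4_{jj''}U_{j''}\Gamma_{jj'}=\delta_{j'j''}\gamma_{jj'}+\tO(J^{-1/2})\,.
\end{equation}
The next lemma reduces the interaction between partners to this one function.

\begin{lemma}\label{pair}
Let $j\sim j'$, let $h\in L^2(\T)$ be real, and put $g:=\Xi^7_{jj'}h$. There is a real $w$, linear in $h$, such that $k^{3/2}\|w\|+\|P_jw\|\les\|h\|$ and, for all $j''\sim j$,
$$
\Xi^4_{jj''}U_{j''}P_jw=\delta_{j'j''}\big(g-\langle g,\gamma_{jj'}\rangle\gamma_{jj'}\big)+\tO(J^{-1/2})\|h\|\,.
$$
Up to $O(k^{-\infty})$, both $w$ and $\Gamma_{jj'}$ are microlocalized where $|p_j|\le CJ^{-7}k^2$ and $Q_j<0$.
\end{lemma}

\begin{proof}
Extend $\psi$ from a neighbourhood of its maximum to $\R^3$, with $-Ck\le\psi''\le-ck$, and put $\D:=\nabla+\nabla\psi$. For $Y=\D^*v$ we have Bochner's identity
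$$
\|\D\cdot Y\|^2=\sum_{i,l}\|\D_i^*Y_l\|^2-2\int\psi''Y\cdot Y\,.
$$
Hence $\D\cdot\D^*$, whose kernel is spanned by $e^\psi$, has a spectral gap $ck$. We can thus solve $\D\cdot Y=g-\langle g,\gamma_{jj'}\rangle\gamma_{jj'}$, up to an exponentially small error, with $k^{1/2}\|Y\|+\|\D Y\|\le C\|g\|$. We then apply to $Y$ the cutoff $\Xi^7_{jj'}$ with its radius multiplied by $4$. This adds $O(J^7k^{-1/2})\|h\|$ to the equation, and gives in addition $\|\D^2Y\|\le CJ^{-7}k\|h\|$.

We take $w:=\W\cdot Y$, where $\W$ is a vector of random waves of $I_{j'}$ of order $-1$. Since $\D_j=\D-\alpha_{j'}$,
\begin{equation}\label{Pw}
P_jw=(P_{j'}^*\W)\cdot Y+\U^{(1)}\D Y+\U^{(2)}\D^2Y\,.
\end{equation}
The coefficients $\U^{(1)}$ and $\U^{(2)}$ are waves of orders $0$ and $-1$. The wave $P^*_{j'}\W$ has order $1/2$, because the symbol $\bar p_{j'}$ vanishes at the centres of the beams. The bounds on $w$ and $P_jw$ follow.

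By (\ref{Pw}) and part 3 of Lemma \ref{random}, we may replace $U_{j''}P_jw$ by its expectation, computed with $Y$ held fixed. This is zero for $j''\ne j'$. For $j''=j'$ we use Green's identity
$$
U_{j'}P_jw-wP_{j'}U_{j'}=\D\cdot A\big(w\,\D_{j'}U_{j'}-U_{j'}\D_jw\big)\,.
$$
It shows that the expectation is $\D\cdot(\mathcal NY)+O(J^{-7})\|h\|$, where the matrix $\mathcal N$ has the columns
$$
A\,\EE\big(\W_l\,\D_{j'}U_{j'}-U_{j'}(\nabla-\alpha_{j'})\W_l\big)\,,\qquad l=1,2,3\,.
$$
For $\W_0:=k^{-2}\D_{j'}U_{j'}$ this matrix is
$$
\mathcal N_0=\frac A{k^2J}\sum_{b,y}\big|a_{by}(k^{1/2}(x-y))\big|^2\big(\alpha_{j'}\otimes\alpha_{j'}+\xi_b\otimes\xi_b\big)+O(k^{-1/2})\,,
$$
where $a_{by}$, $\xi_b$ are those of $U_{j'}$. It has a bounded inverse, because the $\xi_b$ fill an arc of $\Sigma_{j'}(x)$. Its derivatives of order $s$ are $O(k^{s/2})$. So $\W:=\tilde\chi_j(\mathcal N_0^{-1})^T\W_0$ is a wave of order $-1$, and for it $\mathcal N=1$ near the support of $Y$, up to an error $O(k^{-1/2})$ with bounded gradient. This proves the formula.

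Finally, $w$ and $\Gamma_{jj'}$ are microlocalized within $O(J^{-7})$, in the variables $(x,\xi/k)$, of points where $\alpha_j=-\alpha_{j'}$ and $\xi$ is a frequency of $U_{j'}$. There $p_j=0$, and $Q_j+Q_{j'}<0$ by (\ref{Q}).
\end{proof}

We can now correct all the cells at once. For a family $f=(f_j)$ of real functions on $\T$ put $|f|:=\sup_j\|f_j\|_j$.

\begin{theorem}\label{linear}
There are real functions $V=\sum V_j$ and $w_j$ on $\T$, and real numbers $d_{jj'}=-d_{j'j}$ for $j\sim j'$, all linear in $f$, with the following properties. The spectrum of $V_j$ lies in $ck_j\le|\xi|\le Ck_j$, and
$$
\Omega(k)\|V_j\|\les J^{1/4}|f|\,,\qquad[w_j]_2\les J^{-9}|f|\,,\qquad|d_{jj'}|\les|f|\,.
$$
Moreover, with $\Gamma_j:=\Omega(k)^{-1}\sum_{j'\sim j}d_{jj'}\Gamma_{jj'}$,
\begin{equation}\label{lin}
\big\|\chi_j\big(P_jw_j+J^{-1/4}VU_j-f_j-\Gamma_j\big)\big\|_j\les J^{-1/2}|f|\,.
\end{equation}
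\end{theorem}

\begin{proof}
Let $|f|=1$. We first choose $V$, so as to remove the error in the region selected by $\Pi_j^0$. Put $h_j:=\Omega(k)\Pi_jf_j$, so that $\|h_j\|\le C$. For $j'\sim j$ apply Lemma \ref{pair} to $U_{j'}h_j$. Call $w_{jj'}$ the resulting function and $c_{jj'}$ the number $\langle g,\gamma_{jj'}\rangle$. Put
$$
z_j:=h_j-\sum_{j'\sim j}\big(P_jw_{jj'}+\tfrac12c_{jj'}\Gamma_{jj'}\big)\,,\qquad
V_j:=J^{1/4}\Omega(k)^{-1}U_j^\flat z_j\,.
$$
The frequencies of $z_j$ stay at distance $\rho k$ from those of $U_j^\flat$. So, changing $V_j$ by $O(k^{-\infty})$, we give it the stated spectrum. In particular $\|\langle D\rangle^{-1/100}V\|_\A\le C$.

Consider the effect $\Omega(k_{j'})J_{j'}^{-1/4}\Pi^0_{j'}V_jU_{j'}$ of $V_j$ on a cube $I_{j'}$. If $k_j/k_{j'}$ is larger than a fixed constant, or smaller than its inverse, this is $O(\max(k_j,k_{j'})^{-\infty})$, because the frequencies do not match. Otherwise we use part 2 of Lemma \ref{random}, with $s=10$ for $h_j$ and $s=7$ for the rest of $z_j$. For partners we also use Lemma \ref{pair} and (\ref{Gam}). Up to $\tO(J^{-1/2})$ the effect is $\Pi_j^0z_j$ if $j'=j$, it is $\frac12c_{jj'}\Pi^0_{j'}\Gamma_{j'j}$ if $j'\sim j$, and it is zero in the other cases. Therefore, putting
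$$
d_{jj'}:=\tfrac12(c_{j'j}-c_{jj'})\,,\qquad w_j':=\Omega(k)^{-1}\sum_{j'\sim j}w_{jj'}\,,
$$
the function
$$
r:=m_j(D)\big(f_j+\Gamma_j-J^{-1/4}VU_j-P_jw_j'\big)
$$
satisfies $\|\Pi_j^0r\|\les J^{-1/2}$. By Lemma \ref{prod}, $\|r\|\les J$.

It remains to invert $P_j$ elsewhere. Write $\chi_j=\Pi_j^0+\Op(\pi_1)+\Op(\pi_2)$, with
$$
\pi_1:=\chi_j\big(1-\chi(J^{10}|p_j|/k^2)\big)\,.
$$
For $u_1:=\Op(\pi_1/p_j)r$ the calculus gives
$$
\|\langle D/k\rangle^2u_1\|\le CJ^{10}k^{-2}\|r\|\,,\qquad\|P_ju_1-\Op(\pi_1)r\|\le CJ^{20}k^{-1}\|r\|\,.
$$
By Sobolev's inequality $\|u_1\|_\infty\le CJ^{10}k^{-1/2}\|r\|$.

On the support of $\pi_2$ we have $Q_j\ge C_0/2$. Let $\Pi'$ be a cutoff with bounded derivatives in $(x,\xi/k)$, equal to $1$ near this support and supported where $Q_j\ge C_0/4$. Let $P$ be $P_j$ with its symbol cut off outside $|\xi|\le Ck$. Near the support of $\Pi'$ the principal symbol of $[P,P^*]$ is $8|\alpha_j|^3Q_j$. Since $\|P^*v\|^2\ge\langle[P,P^*]v,v\rangle$, G\aa rding's inequality yields
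$$
\|v\|\le Ck^{-3/2}\|P^*v\|+C\|(1-\Pi')v\|\,.
$$
By duality $r=Pu+(1-\Pi')^*r'$, where $u,r'$ are real, linear in $r$, and $k^{3/2}\|u\|+\|r'\|\le C\|r\|$. Put $u_2:=\Op(\pi_2)u$. Commuting $\Op(\pi_2)$ with $P$ we get
$$
\|P_ju_2-\Op(\pi_2)r\|\le CJ^{10}k^{-1/2}\|r\|\,.
$$
For each $x$ the support of $\pi_2(x,\cdot)$ lies in a tube of volume $CJ^{-20}k^3$ around $\Sigma_j(x)$. Hence $\|u_2\|_\infty\le CJ^{-10}\|r\|$, by the Cauchy--Schwarz inequality.

We take $w_j:=w_j'+m_j(D)^{-1}(u_1+u_2)$. Then (\ref{lin}) follows from (\ref{conj}). The bound on $[w_j]_2$ holds because the multiplier $\chi(|\xi|/C_1k)/m_j$ has a kernel with $L^1$ norm $\les1$.
\end{proof}

\section{The field outside a ball}

We now pass from the scalar operator to (\ref{bel}). The operators $\D_j$, $\D_j\times$ and $\D_j\cdot$ form Witten's deformation \cite{W} of the de Rham complex on $\T$. Its Laplacians have the form $\square=-\Delta+|\alpha_j|^2+O(k)$, so they are elliptic and at least $ck^2$. Put
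$$
T_j:=(\D_j\times)^*\square^{-1}\,,\qquad T_j':=(\D_j\cdot)^*\square^{-1}\,.
$$
Then
\begin{equation}\label{hodge}
\D_j\times T_j+T_j'\,\D_j\cdot{}=1\,,\qquad\D_j\cdot T_j'=1\,.
\end{equation}
The operators $kT_j$ and $kT_j'$ are semiclassical operators of order $-1$, of the kind considered in Lemma \ref{prod}. The principal symbol of $T_j$ is a cross product, hence an antisymmetric matrix. Therefore the principal symbol of $\D_j\cdot AT_jA\D_j$ vanishes, and
\begin{equation}\label{cancel}
[\D_j\cdot AT_jA\D_jv]_0\les[v]_0\,.
\end{equation}
Because of this cancellation, the magnetic field perturbs the scalar equation only by a term of order zero.

The next theorem has two parameters, which will be used in Section 6. The first is a real source $g$ near the origin. The second is a real function $\vs_0$ supported in $B_5$, extended periodically, which describes an inclusion. It ranges over a set $\mathcal S\ni0$ with a common bound $|\hat\vs_0(\xi)|\le C_{\mathcal S}\exp(-c_{\mathcal S}|\xi|^{1/2})$. For the moment the inclusion at the origin is left out.

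\begin{theorem}\label{exterior}
Fix $k_0$ large. There is $\tau_0>0$ such that the following holds for every $\mathcal S$ and all $N\ge N(\mathcal S)$. For $\vs_0\in\mathcal S$ and $g\in H_0^1(B_8\setminus\overline B_3;\R^3)$ of norm at most $\tau_0$, there are a real $\vs\in C^\infty(\T)$ and a real field
$$
E=\sum_j\chi_je^{\phi_j}E_j\,,\qquad\|E_j\|_{H^1}\les k^2\,,
$$
such that, for $|x|>3$,
\begin{equation}\label{ext}
\curl E-\sigma^2AE=g+Z\,,\qquad Z:=\sum_j\chi_je^{\phi_j}T_j'(\sigma\Gamma_j)\,.
\end{equation}
Here $\sigma=e^\vs$ in $B_9$ and $\sigma=e^{\vs+\vs_0}$ elsewhere, and the $\Gamma_j$ are given by Theorem \ref{linear} for some $f$ with $|f|\le1$.

For each $s$ the pair $(E,\vs)\in H^1(B_9)\times C^s$ is bounded and Lipschitz in $g$, with constants which depend on $k_0$ but not on $N$ or $\mathcal S$. It is continuous in $\vs_0$, and it changes by $O(2^{-cN})$ when $\vs_0$ is replaced by $0$.
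\end{theorem}

\begin{proof}
The unknowns are $f=(f_j)$ and a family $G=(G_j)$ of real vector fields on $\T$. They range over the unit ball of the norm $|f|+\sup_jk_j^2[G_j]_1$. Let $V$, $w_j$, $\Gamma_j$ be given by Theorem \ref{linear}, and put
$$
v_j:=J^{-1/4}U_j+w_j\,,\qquad\text{so that}\quad[v_j]_2\les J^{-1/4}\,.
$$
Apply to $V_j$ a parametrix of $\dv A\nabla$, cut off the result to frequencies $\asymp k_j$, and let $\vs$ be the sum of these functions. Then $\vs$, $\nabla\vs$ and $\dv A\nabla\vs-V$ are $O(|f|)$ in $\A$.

In the equations of the cube $I_j$ we use the periodic function $\sigma=e^\vs$ if $|o_j|<N/10$, and $\sigma=e^{\vs+\vs_0}$ otherwise. On $I_j^*$ this agrees with the statement, and it is the function meant in $T_j'(\sigma\Gamma_j)$. In the second case $\log k_j\ge cN$. So for $N\ge N(\mathcal S)$ the constants which depend on $\mathcal S$ are absorbed by $\les$. Thus multiplication by $\sigma^{\pm1}$, by $\nabla\sigma$ and by $\sigma^{-1}\dv A\nabla\sigma-V$ has norm $\les1$ for $[\,\cdot\,]_0$.

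Since $T_j$ has norm $\les k^{-1}$, the equation
\begin{equation}\label{Ej}
E_j=\D_j(v_j/\sigma)+T_j(\sigma^2AE_j+G_j)
\end{equation}
determines $E_j$, with $[E_j]_0\les kJ^{-1/4}$ and $\|E_j\|_{H^1}\les k^2$. By (\ref{hodge}),
\begin{equation}\label{res}
\D_j\times E_j-\sigma^2AE_j=G_j+T_j'(\sigma F_j)\,,\qquad F_j:=-\sigma^{-1}\D_j\cdot(\sigma^2AE_j+G_j)\,.
\end{equation}
We claim that
\begin{equation}\label{K}
\|F_j-(P_j+V)v_j\|_j\les J^{-1/4}\,.
\end{equation}
Insert (\ref{Ej}) in $F_j$. The first term of (\ref{Ej}) gives exactly $(P_j+\sigma^{-1}\dv A\nabla\sigma)v_j$. The terms containing $G_j$ are $\tO(k^{-1})$. There remains $\D_j\cdot\sigma^2AT_j(\sigma^2AE_j)$. The operator $\D_j\cdot\sigma^2AT_j$ has norm $\les1$, and by (\ref{Ej})
$$
[\sigma^2AE_j-A\D_j(\sigma v_j)]_0\les J^{-1/4}\,.
$$
After moving the factor $\sigma^2$ past the divergence we can apply (\ref{cancel}) to $\sigma v_j$. This proves (\ref{K}).

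Put $R_j:=F_j-f_j-\Gamma_j$. By Lemma \ref{prod}, $\|Vw_j\|_j\les J^{-8}$. Together with (\ref{lin}) and (\ref{K}) this gives
\begin{equation}\label{R}
\|\chi_jR_j\|_j\les J^{-1/4}\,,\qquad\|R_j\|\les k^2\,.
\end{equation}

The errors made near the boundary of a cube are passed to its neighbours. On $\R^3$ define
$$
H:=\sum_je^{\phi_j}\Big(\chi_jT_j'\big(\sigma(1-\chi_j)R_j\big)+\nabla\chi_j\times E_j\Big)\,.
$$
Since $\square\ge ck^2$, Agmon's estimate shows that the bracket is $O(e^{-c\delta k})$ in $H^1(1.1I_j)$, with $c$ independent of $\delta$. We may assume $c\delta>3c_1$. Outside $1.1I_j$ we use part 4 of Lemma \ref{weight}. Let $\chi_j'$ be smooth functions, with uniformly bounded derivatives, supported in $(1+\delta)I_j\setminus B_{5/2}$, whose sum is $1$ outside $B_3$. We obtain
\begin{equation}\label{H}
\|\chi_j'e^{-\phi_j}H\|_{H^1}\le Ce^{-c_1k/2}\,.
\end{equation}

Consider the map
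$$
(f,G)\mapsto\big(-\chi_jR_j\,,\ \chi_j'e^{-\phi_j}(g-H)\big)_j\,.
$$
It is built from linear maps, products, the exponential in $\A$ and a convergent Neumann series. Hence the bounds (\ref{R}) and (\ref{H}) hold for Lipschitz constants as well. For large $k_0$, and then small $\tau_0$, it is a contraction of the unit ball with constant $1/2$. At the fixed point $F_j=\Gamma_j+(1-\chi_j)R_j$. Multiplying (\ref{res}) by $\chi_je^{\phi_j}$ and summing, we obtain (\ref{ext}).

The dependence on the parameters follows from the contraction principle. Note that $\vs_0$ enters only the components with $|o_j|\ge N/10-1$, and that these are $O(2^{-cN})$.
\end{proof}

\section{Filling the ball}

From now on $k_0$ is fixed and constants may depend on it. By the Arzel\`a--Ascoli theorem there is a sequence of periods $N$ along which $(E,\vs)$ converges in $L^2(B_9)\times C^s(\overline B_9)$ for every $s$. The convergence is uniform for $\vs_0\in\mathcal S$ and for $g$ in compact sets. The limit $(E_g,\vs_g)$ does not depend on $\vs_0$, and it is a Lipschitz function of $g$ with values in $H^1\times C^s$. Since $Z$ vanishes in $B_9$,
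\begin{equation}\label{lim}
\curl E_g-e^{2\vs_g}AE_g=g\qquad\text{in }B_9\setminus\overline B_3\,.
\end{equation}

A solution of $\curl E=\ve E$, with $\ve$ smooth and positive definite, is an eigenform of the Hodge Laplacian of the metric $(\det\ve)\,\ve^{-1}$. We shall use elliptic regularity and unique continuation \cite{AKS} for such solutions.

\begin{lemma}\label{nonzero}
There is an arbitrarily small $g_*\in C_c^\infty(B_4\setminus\overline B_3;\R^3)$ such that $E_{g_*}$ has no zero on $\partial B_4$.
\end{lemma}

\begin{proof}
Let $g$ and $g+h$ be small in $H^2$, and let $\mathcal G$ be the Dirichlet Green operator of $-\dv A\nabla$ in $B_9$. By (\ref{lim}), the curl of $E_{g+h}-E_g$ is $O(\|h\|_{H^1})$ in $H^1$. So is $\dv A(E_{g+h}-E_g)+e^{-2\vs_g}\dv h$. Since $H^2\subset C^0$, near $\partial B_4$ we have the pointwise estimate
$$
E_{g+h}-E_g=\nabla\mathcal G(e^{-2\vs_g}\dv h)+O(\|h\|_{H^1})\,.
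$$

Fix $x_0\in\partial B_4$ and take $h=h_0((x-x_0)/t)$, with $h_0$ compactly supported in the open half-space $\{y\cdot x_0<0\}$. As $t\to0$ we have $\|h\|_{H^1}=O(t^{1/2})$. The main term at $x_0$ tends to $e^{-2\vs_g(x_0)}\int G_0''h_0$, where $G_0$ is the fundamental solution with coefficients frozen at $x_0$. The Hessian $G_0''$ is invertible away from the origin. We thus find a three-dimensional space $\mathcal E\subset C_c^\infty(B_4\setminus\overline B_3;\R^3)$ and a neighbourhood $O$ of $x_0$ in $\partial B_4$ such that
$$
|E_{g+h}(x)-E_g(x)|\ge\|h\|_{H^1}\,,\qquad x\in O\,,\ h\in\mathcal E\,.
$$

Cover $\partial B_4$ by finitely many such sets $O$, and let $g$ vary near $0$ in the sum of the corresponding spaces. The fields $E_g$ are uniformly Lipschitz on $\partial B_4$. So in each coset of $\mathcal E$, the $g$ for which $E_g$ has a zero in $O$ form a Lipschitz image of a subset of $O$. This is a null set, and Fubini's theorem concludes the proof.
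\end{proof}

Let $\mathcal C$ be the set of the sources $g_*+g'$, with $g'$ in a small closed ball of $H_0^2(B_8\setminus\overline B_7;\R^3)$. It is convex, and compact in $H^1$.

\begin{lemma}\label{contact}
For $g\in\mathcal C$ there are a field $\tilde E_g$ and a smooth, real, positive definite matrix $\ve_g$ on $B_9$, equal to $E_g$ and $e^{2\vs_g}A$ outside $B_4$, such that $\curl\tilde E_g=\ve_g\tilde E_g$ in $B_7$. The map $g\mapsto\ve_g$ is continuous in the supremum norm.
\end{lemma}

\begin{proof}
We use Eliashberg's existence theorem \cite{El}, in the relative form of \cite{BEM}, Theorem 1.1. On a compact connected oriented $3$-manifold with boundary, let a nowhere vanishing $1$-form satisfy $\alpha\wedge d\alpha>0$ near the boundary. Then it can be changed away from the boundary into a form which satisfies this inequality everywhere. For vector fields the inequality reads $E\cdot\curl E>0$.

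By (\ref{lim}) and Lemma \ref{nonzero}, $E_{g_*}$ satisfies it near $\partial B_4$. The degree of $E_{g_*}$ on this sphere may be different from zero. The field
$$
(\sin x_3+\cos x_2,\ \sin x_1+\cos x_3,\ \sin x_2+\cos x_1)
$$
is equal to its curl, and has non-degenerate zeros of opposite indices at $-\frac\pi4(1,1,1)$ and $\frac{3\pi}4(1,1,1)$. We place translates of it in small disjoint balls of $B_4$, one zero in each, so that the indices add up to that degree. By Hopf's theorem these data extend without zeros to the rest of $B_4$. Eliashberg's theorem gives an extension $\tilde E_{g_*}$ with $\tilde E_{g_*}\cdot\curl\tilde E_{g_*}>0$ there.

Where this inequality holds, the positive definite matrices $\ve$ with $\ve\tilde E_{g_*}=\curl\tilde E_{g_*}$ form a non-empty convex set, in which we can make smooth local choices. Near the small balls we take the identity, and near $\partial B_4$ we take $e^{2\vs_{g_*}}A$. A partition of unity gives $\ve_{g_*}$.

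For general $g$ we interpolate between $(\tilde E_{g_*},\ve_{g_*})$ and $(E_g,e^{2\vs_g}A)$ with a fixed cutoff, in a thin shell just inside $\partial B_4$. The resulting field $e$ does not vanish in the shell, and the equation holds up to a small smooth error $r$ supported there. We remove the error by adding to the matrix
$$
\frac{r\otimes e+e\otimes r}{|e|^2}-\frac{(r\cdot e)\,e\otimes e}{|e|^4}\,.\qedhere
$$
\end{proof}

The matrix $\ve_g$ is not a multiple of $A$, so we cannot repeat it periodically without changing the symbols $p_j$. We approximate it in the sense of $H$-convergence (see \cite{MT}). On symmetric matrix fields with fixed ellipticity bounds this convergence is metrizable, compact and local. It is implied by convergence in $L^1$, and it commutes with multiplication by a positive continuous function. Uniformly close sequences have uniformly close limits. By a theorem of Marino and Spagnolo \cite{MS}, every such field is the $H$-limit of scalar fields, whose bounds depend only on its ellipticity bounds.

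\begin{lemma}\label{iso}
There are sets $\mathcal S_\nu$ as in Section 5, $\nu\in\mathbb N$, and continuous maps $\mathcal C\ni g\mapsto\vs_{0,\nu}(g)\in\mathcal S_\nu$, uniformly bounded in $L^\infty$, with the following property. If $g_\nu\to g$ in $\mathcal C$, then $\exp(2\vs_{0,\nu}(g_\nu)+2\vs_{g_\nu})\,A$ $H$-converges to $\ve_g$ in $B_9$.
\end{lemma}

\begin{proof}
For each $g$, the field $M_g:=e^{-2\vs_g}\ve_g$ is the $H$-limit of a sequence $\kappa_{g,l}A$. Here the scalar functions $\kappa_{g,l}$ equal $1$ outside $B_4$ and have fixed positive bounds. Indeed we can freeze $A$ on small cubes and apply the theorem of Marino and Spagnolo after a linear change of variables.

Take a finite partition of unity $(s_i)$ on $\mathcal C$ and points $g_i$ such that $|M_g-M_{g_i}|\le1/\nu$ on the support of $s_i$. Divide $\{|x_1|<4\}$ into consecutive slabs of widths $8s_i(g)$, and use $\kappa_{g_i,l}$ in the $i$-th slab. The resulting function $\kappa$ is continuous in $g$ with values in $L^1(B_9)$. By locality, as $l\to\infty$, the field $\kappa A$ $H$-converges to the field which equals $M_{g_i}$ in the $i$-th slab, hence is within $1/\nu$ of $M_g$. This remains true along convergent sequences of sources, so it holds uniformly in $g$.

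We fix $l$ large. Then we let $\vs_{0,\nu}(g)$ be the convolution of $\frac12\log\kappa$ with a sufficiently narrow, compactly supported mollifier of Gevrey class $2$.
\end{proof}

\begin{theorem}\label{match}
There are arbitrarily large periods $N$ with the following property. For a suitable $(g,\vs_0)$, the field $E$ of Theorem \ref{exterior} can be changed inside $B_8$ into a real field $\tilde E\ne0$ such that
\begin{equation}\label{all}
\curl\tilde E-\sigma^2A\tilde E=Z\qquad\text{in }\R^3\,,
\end{equation}
where now $\sigma=e^{\vs+\vs_0}$ everywhere. The norm of $\tilde E$ in $L^2(B_9)$ is bounded independently of $N$.
\end{theorem}

\begin{proof}
Embed $B_9$ in a fixed flat torus. Given a smooth, real, positive definite $\ve$ on $\overline B_9$, extend it by the constant $1+i$ and consider
\begin{equation}\label{aux}
\curl w-\ve w=F\,,\qquad w,F\in L^2\,.
\end{equation}
Eliminating the gradient part of $w$ by the Lax--Milgram lemma, we see that this is a Fredholm problem of index zero. If $F=0$, the imaginary part of the energy identity gives $w=0$ outside $B_9$, and unique continuation gives $w=0$ everywhere. So (\ref{aux}) has a unique solution.

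Suppose that $\ve_\nu$ $H$-converges to $\ve$, all these matrices being as above, and that $F_\nu\to F$. Then $w_\nu\to w$ weakly. Indeed, if $w_\nu$ is bounded, then $\curl w_\nu$ is bounded and $\dv\ve_\nu w_\nu$ converges in $H^{-1}$. By the div-curl lemma \cite{MT}, every weak limit solves (\ref{aux}) and the energies $\int\ve_\nu w_\nu\cdot\bar w_\nu$ converge. If $w_\nu$ were unbounded, the same argument after normalization would give a non-zero solution with $F=0$.

For each $\nu$ choose $N_\nu\ge\max(\nu,N(\mathcal S_\nu))$ in our sequence of periods. We take it so large that, for all $g\in\mathcal C$, the pair $(E,\vs)$ with parameters $(g,\vs_{0,\nu}(g))$ is within $1/\nu$ of $(E_g,\vs_g)$ in $L^2\times C^0$. Let the cutoff function $\beta_1$ be $0$ on $B_5$ and $1$ outside $B_6$. Let $\beta_2$ be $1$ near $\overline B_7$ and supported in $B_8$. Let $w$ solve (\ref{aux}) with
$$
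\ve=e^{2\vs+2\vs_{0,\nu}(g)}A\,,\qquad F=\nabla\beta_1\times E\,,
$$
and put $\tilde E:=\beta_1E-\beta_2\re w$. By (\ref{ext}),
$$
\curl\tilde E-\sigma^2A\tilde E=Z+g-\mathcal T_\nu(g)\,,\qquad\mathcal T_\nu(g):=g_*+\nabla\beta_2\times\re w\,.
$$

Let $\nu\to\infty$ and $g_\nu\to g$ in $\mathcal C$. By Lemma \ref{iso}, $w$ tends weakly to the solution of (\ref{aux}) with $\ve=\ve_g$ and $F=\nabla\beta_1\times E_g$. By Lemma \ref{contact} this solution is $(\beta_1-1)\tilde E_g$, which vanishes outside $B_6$. In $B_9\setminus\overline B_6$ the fields $w$ solve homogeneous equations with uniformly smooth coefficients. Hence $\mathcal T_\nu(g_\nu)\to g_*$ in $H^2$.

Since $\mathcal C$ is compact, for large $\nu$ the continuous map $\mathcal T_\nu$ sends $\mathcal C$ into itself. By Schauder's theorem it has a fixed point, for which (\ref{all}) holds. Along a subsequence the fields $\tilde E$ are bounded in $L^2(B_9)$ and tend weakly in $B_7$ to some $\tilde E_g$. This limit is not zero, by Lemma \ref{nonzero}.
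\end{proof}

\section{The bound state}

It remains to show that the term $Z$ in (\ref{all}) vanishes. This gives our main result.

\begin{theorem}\label{main}
For every $\tau>0$ there are an integer $N$, a diagonal positive definite matrix $A$ of real $\Z^3$-periodic trigonometric polynomials with $|A-1|\le\tau$, and a positive $N\Z^3$-periodic function $\sigma\in C^\infty(\R^3)$ with the following property. The Maxwell operator with $\ve=\mu=\sigma^2A$ has the eigenvalues $\pm1$, of infinite multiplicity. It has eigenfunctions $(E,\mp iE)$, where $E$ is real and smooth, and
$$
|E(x)|\le C\exp\big(-e^{c|x|}\big)\,.
$$
\end{theorem}

\begin{proof}
We may assume $\tau<1$. Let $\tilde E$ be given by Theorem \ref{match}, with $N$ large. The operator $\curl-\sigma^2A$ is symmetric and periodic. So for each $n\in N\Z^3\setminus\{0\}$
\begin{equation}\label{sym}
\int Z(x)\cdot\tilde E(x+n)\,dx=\int Z(x)\cdot\tilde E(x-n)\,dx\,.
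\end{equation}
Let $j\sim j'$ be the cubes centred at $x_n$ and $x_{-n}$. Put
$$
\gamma:=\gamma_{jj'}\,,\qquad\Lambda:=\|\chi_j^2e^{\phi_j+\phi_{j'}}\|\,,\qquad d:=\sup_{i\sim i'}|d_{ii'}|/k_i<\infty\,.
$$
Note that $\Lambda\ge ck^{-3/4}e^{\psi_n(x_n)}$.

We evaluate the left side of (\ref{sym}). On each cube, $e^{-\phi}\tilde E$ is bounded in $L^2$ by a power of the local frequency, and $e^{-\phi}Z$ by $d$ times such a power. By part 5 of Lemma \ref{weight}, the region $|x-x_n|\ge\delta/5$ contributes $O(d\Lambda e^{-ck})$. In the remaining ball only the terms of the cubes $j$ and $j'$ are present. Up to that error the left side is thus
$$
\Lambda\,\Omega(k)^{-1}\sum_{j''\sim j}d_{jj''}\int\gamma\,T_j'(\sigma\Gamma_{jj''})\cdot E_{j'}\,.
$$

We insert (\ref{Ej}), and use $\|\gamma v\|\le C[v]_0$. The second term of (\ref{Ej}) contributes $\tO(k^{-1})$ to each integral. In the first term we integrate by parts and use $\D_j\cdot T_j'=1$. The terms with $\nabla\chi_j$ are exponentially small, and by (\ref{Gam}) we are left with
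$$
-\int\gamma\,\Gamma_{jj''}\big(J^{-1/4}U_{j'}+w_{j'}\big)=-J^{-1/4}\big(\delta_{j'j''}+\tO(J^{-1/2})\big)\,.
$$
Hence the left side of (\ref{sym}) equals
$$
-\Lambda\,\Omega(k)^{-1}J^{-1/4}\big(d_{jj'}+\tO(J^{-1/2})\,k\,d\big)\,.
$$
The right side is given by the same expression, with $d_{j'j}=-d_{jj'}$ in place of $d_{jj'}$. Therefore $|d_{jj'}|/k\les J^{-1/2}d$. Since $k\ge2^{N/4}$, for large $N$ this gives $d\le d/2$. So $d=0$ and $Z=0$.

Thus $E:=\tilde E$ is a non-zero solution of (\ref{bel}), and in particular $\dv\sigma^2AE=0$. Its decay follows from $\phi\asymp-k$ and from elliptic estimates, which are uniform by periodicity. Its lattice translates span a space of infinite dimension.
\end{proof}

\begin{remark}
For the smooth periodic metric $(\det\ve)\,\ve^{-1}$ on $\R^3$, equation (\ref{bel}) reads $*dE=E$. So this metric carries a Beltrami field of finite energy, and its Hodge Laplacian has the eigenvalue $1$ on coclosed $1$-forms. For the Euclidean metric there is no non-zero Beltrami field of finite energy \cite{Na}.
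\end{remark}

\begin{remark}
By Morame's theorem \cite{Mo} one cannot take $\tau=0$. The smallness in Theorem \ref{main} concerns only the values of $A-1$: the derivatives of $A$, the contrast of $\sigma$ and the period are large. The proof uses $\mu=\ve$, and it does not decide the case of an anisotropic permittivity with constant permeability.
\end{remark}

\end{document}
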